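# Viehweg hyperbolicity and a sharp Arakelov inequality for topologically equisingular families of stable pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Casalaina-Martin and Zhjeqi proved that $K_{\mathcal X}+\Delta$ is big when a smooth proper Deligne–Mumford stack $\mathcal X$ carries a KSBA stable family of maximal variation that is relatively snc and klt outside $\Delta$. We prove this for arbitrary semi-log canonical fibres, assuming only local topological triviality outside $\Delta$. This settles a conjecture of S. G. Park. We also strengthen bigness to an Arakelov inequality with the optimal constant, over bases of any dimension, and prove the Kebekus–Kovács inequality for these families.

## 1. Introduction

We work over $\mathbb C$. Locally stable and stable families are as in [Kol]. They are projective, of relative dimension $n\ge1$, with semi-log canonical (slc), possibly reducible, fibres. Bigness and pseudo-effectivity on a stack refer to its coarse space.

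**Definition.** A locally stable family $(Y,D)\to S$ over a smooth variety is *topologically equisingular* if every point of $Y$ has a Euclidean neighbourhood $W$ with a homeomorphism of pairs
$$(W,\,W\cap\operatorname{Supp}D)\cong(W_0,D_0)\times\mathbb B$$
over an open ball $\mathbb B\subset S$. Over a stack, we impose this on étale charts.

Let $(Y,D)\to S$ be stable, with $S$ smooth and affine. An *equisingular model of level $m$* is a topologically equisingular locally stable family $(Y',D')\to S$ with a birational $S$-map $Y'\dashrightarrow Y$, under which sections of $m(K_{Y/S}+D)$ pull back to sections of $m(K_{Y'/S}+D')$. Both divisors are required to be Cartier. A stable family *has equisingular models* if, on each member of some étale covering of the base, it has a model that is of level $m$ for all sufficiently divisible $m$.

Relatively snc families are topologically equisingular. So are Whitney equisingular families, by Thom's first isotopy lemma, and topological triviality is strictly weaker than the Whitney conditions [BS]. Families with a simultaneous log resolution have equisingular models, as do relative log canonical models of relatively snc families.

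Consider stable pairs of dimension $n$ and volume $v$. For sufficiently divisible $m$, the sheaf $\mathcal E_m=f_*\mathcal O(m(K_{Y/S}+D))$ is a vector bundle of some rank $r_m$, compatible with base change. Its determinant descends to a $\mathbb Q$-line bundle $\lambda_m$ on the coarse moduli space. The CM class satisfies
$$\frac{\lambda_{\rm CM}}{(n+1)v}=\lim_m\frac{\lambda_m}{m\,r_m}.\tag{1}$$
If $f$ is defined over a dense open substack of $\mathcal X$, the moduli map is defined in codimension one on the coarse space of $\mathcal X$. Pulling back gives classes $\lambda_m(f)$ and $\lambda_{\rm CM}(f)$. If $f$ extends to a stable family over $\mathcal X$, then $\lambda_{\rm CM}(f)=f_*\big((K_{\mathcal Y/\mathcal X}+\mathcal D)^{n+1}\big)$.

**Theorem A.** *Let $\mathcal X$ be a smooth proper integral Deligne–Mumford stack with projective coarse space, and let $\Delta$ be a reduced divisor. Let $f$ be a stable family of $n$-dimensional pairs of volume $v$ over $\mathcal X\setminus\Delta$. Assume that $f$ is topologically equisingular or, more generally, has equisingular models.*

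**(a)** *If $\operatorname{Var}f=\dim\mathcal X$, then $K_{\mathcal X}+\Delta$ is big.*

**(b)** *Suppose that $\operatorname{Var}f=\dim\mathcal X$, or that $\Delta$ has normal crossings and $K_{\mathcal X}+\Delta$ is pseudo-effective. Then*
$$\frac n2(K_{\mathcal X}+\Delta)-\frac{\lambda_m(f)}{m\,r_m}\qquad\text{and}\qquad\frac n2(K_{\mathcal X}+\Delta)-\frac{\lambda_{\rm CM}(f)}{(n+1)v}$$
*are pseudo-effective, the first for all sufficiently divisible $m$. For each $n$, the constant $n/2$ cannot be lowered.*

**(c)** *Suppose that $\Delta$ has normal crossings. If $\kappa(K_{\mathcal X}+\Delta)\ge0$, then $\kappa(K_{\mathcal X}+\Delta)\ge\operatorname{Var}f$. If $\mathcal X$ is a variety and $(\mathcal X,\Delta)$ is special in Campana's sense, then $\operatorname{Var}f=0$.*

Applying (a) to a smooth compactification proves [Par, Conjecture 1.5].

**Corollary B.** *The smooth quasi-projective base of a Whitney equisingular KSB-stable family of maximal variation is of log general type.*

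### Previous results and what is new

*Bigness.* Part (a) was known in the following cases.

- Smooth families, by Viehweg–Zuo [VZ1], Campana–Păun [CP] and Popa–Schnell [PS].
- Relatively snc pairs over varieties, by Wei–Wu [WW1].
- Families over varieties with a relatively snc log birational model, by Shentu [She1].
- Whitney equisingular families over varieties, with $D=0$ and Gorenstein rational singularities, by Park [Par].
- Over stacks, relatively snc klt pairs [CMZ1, Theorem A], and smooth fibres of general type [CMZ2], by Casalaina-Martin–Zhjeqi.

Part (a) needs no simultaneous resolution and no Whitney conditions, and it allows all slc singularities. Some equisingularity hypothesis is necessary, as Lefschetz pencils show. The papers [PS] and [Par] also treat fibres that are not of general type, which we do not consider.

*Arakelov inequalities.* Over curves, the constant $n/2$ is due to Viehweg–Zuo [VZ2] for smooth families and to Shentu [She2] for families with snc models. Over bases of dimension $d>1$, non-sharp inequalities were proved by Kovács–Taji [KT] and Shentu [She2, She3]. The constant in [She2] for arbitrary movable curve classes grows exponentially in $mr_m$. (When $K+\Delta$ is ample, [She2] obtains $n/d$ for the single class $(K+\Delta)^{d-1}$.) To my knowledge, (b) is new for $d>1$ even for smooth canonically polarized fibres.

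*Non-maximal variation.* Part (c) was known for smooth and relatively snc families over varieties [JK, Taj, WW2].

### Method

Root covers and their Higgs bundles come from Viehweg–Zuo. The use of Hodge modules and the $V$-filtration comes from Popa–Schnell, and the non-characteristic viewpoint for singular fibres comes from Park. Logarithmic forms and the alternating section on a fibre power are used as in Shentu's work. The threshold argument is that of Campana–Păun.

There are three new steps.

- Multiplying a logarithmic form by a root of a function does not enlarge its microlocal support (Lemma 3.3).
- Topological triviality alone makes that support non-characteristic (Lemma 3.4).
- A bound on Young diagrams gives the constant $n/2$ (Lemma 4.1).

## 2. Results used

**(F1)** If $f:(Y,D)\to S$ is locally stable, $S$ is smooth and $B\subset S$ is an snc divisor (possibly zero), then $(Y,D+f^*B)$ is slc [Kol, 4.54–4.55]. In particular, $Y$ is nodal in codimension one. Base changes and fibre products of locally stable families are locally stable [Kol, Ch. 4], [BHPS].

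**(F2)** The moduli stack of stable pairs with fixed invariants is a proper Deligne–Mumford stack with projective coarse space [Kol, Theorem 8.1], [KP]. For a family of maximal variation, $\lambda_m$ is big for all sufficiently divisible $m$ [KP, Theorem 7.1].

We use Saito's algebraic mixed Hodge modules [Sai1, Sai2], with right $\mathscr D$-modules.

**(H1)** Morphisms and projective direct images are strict for the Hodge filtration $F$.

**(H2)** Let $V_\bullet$ be the $V$-filtration along a smooth hypersurface $t=0$, with $t\partial_t-\alpha$ nilpotent on $\operatorname{gr}^V_\alpha$. For $\alpha>-1$, the map $\partial_t:F_p\operatorname{gr}^V_\alpha\to F_{p+1}\operatorname{gr}^V_{\alpha+1}$ is bijective. The module $\operatorname{gr}^V_{-1}$, with $F$ shifted by one, underlies the mixed Hodge module of unipotent nearby cycles.

**(H3)** Let $j$ be the inclusion of $\{t\neq0\}$ in a smooth $d$-fold $S$. Let $\mathcal H$ be a polarized variation of Hodge structure of geometric origin on $\{t\ne0\}$, and let $\overline{\mathcal H}$ be its Deligne extension with residue eigenvalues in $[0,1)$. On $j_*\mathcal H[d]$,
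$$V_{-1}=\omega_S\otimes\overline{\mathcal H},\qquad V_0=t^{-1}V_{-1},\qquad F_p=\sum_{i\ge0}(F_{p-i}V_0)\,\partial_t^i .$$

**(H4)** Sections of $\overline{\mathcal H}$ have Hodge norm $O(|\log|t||^C)$, locally uniformly along $t=0$ [CKS]. If a nowhere zero holomorphic section $\gamma$ of a Hodge bundle is killed by the Higgs field, then $\log\|\gamma\|$ is plurisubharmonic (psh). This follows from Griffiths' curvature formula; see [Zuo].

**(M)** Let $\mathcal P$ be a perverse sheaf of vector spaces on a complex manifold, and let $\chi$ be holomorphic with $\chi(y)=0$. If $d_y\chi$ lies in the characteristic variety of $\mathcal P$, then $y$ lies in the support of the vanishing cycles $\phi_\chi\mathcal P$ [Mas, Proposition 2.6 of the arXiv version].

The theorems of Campana–Păun and of Campana are stated in §4 and §6.

## 3. The local estimate

### 3.1. Hodge data of a pluriform

Let $Z$ be smooth and quasi-projective over a variety $\mathbf P$. A top form on $Z$ is *logarithmic over $\mathbf P$* if it has at most simple poles on a smooth partial compactification that is projective over $\mathbf P$ and has snc boundary. This does not depend on the compactification, and it is preserved by generically finite pull-back.

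Suppose $(Y,\Gamma)$ is slc and projective over $\mathbf P$. Then an $m$-th root of a section of $m(K_Y+\Gamma)$, taken on an étale cover of an open subset of $Y_{\rm reg}\setminus\operatorname{Supp}\Gamma$, is logarithmic. This is the log canonicity of the normalization.

Let $(Y,D)\to S$ be locally stable over a smooth connected base. Let $s\neq0$ be a section of the Cartier divisor $m(K_{Y/S}+D)$. Let $Y^\circ$ be the locus in $Y\setminus\operatorname{Supp}D$ where the family is smooth and $s\ne0$. Let $Z\to Y^\circ$ be the $\mu_m$-torsor of $m$-th roots of $s$. It carries a tautological relative $n$-form $\eta$. Write $h:Z\to S$.

Over a dense open subset of $S$, the sheaf $\mathcal V=R^nh_*\mathbb Q$ is a variation of mixed Hodge structure. The form $\eta$ is logarithmic on the fibres, so it defines a nonzero section $\sigma$ of $F^n\mathcal V$ [Del]. Take $q$ minimal with $\sigma\in W_q$, and polarize $\mathcal H=\operatorname{gr}^W_q\mathcal V$. We obtain a Higgs bundle with a section:
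$$(E,\theta)=\operatorname{gr}_F\mathcal H=\bigoplus_{p=0}^nE^p,\qquad 0\neq\bar\sigma\in E^n .$$

*Up to bounded factors, the norms $\|\theta(e_1)\cdots\theta(e_k)\bar\sigma\|$, for vector fields $e_i$, are unchanged if we change the polarization or replace $Y^\circ$ by a dense open subset.*

Indeed, two polarizations differ by a flat positive endomorphism, so their norms are uniformly equivalent. Restriction to a dense open subset of $Z$ is injective on $F^n$, which consists of logarithmic forms. Its kernel therefore has $F^n=0$, and so do the weight graded pieces of the kernel. Thus $q$ is unchanged, and $\bar\sigma$ lies in the orthogonal complement of the kernel in $\mathcal H$. That complement is a subvariation, and it embeds in the new variation.

A *germ* is a smooth affine variety $S$ with étale coordinates $t,y_2,\dots,y_d$ such that $S_0=\{t=0\}$ is irreducible and nonempty. Put $S^\circ=S\setminus S_0$. To *shrink* $S$ is to pass to an affine open subset meeting $S_0$. After shrinking, $S^\circ$ lies in any prescribed dense open subset.

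**Theorem 3.1.** *Let $S$ be a germ, and let $(Y,D)\to S$ and $s$ be as above. Let $\delta=1$, or let $\delta=0$ and assume that the family is topologically equisingular. Put $e_1=t^\delta\partial_t$ and $e_i=\partial_{y_i}$ for $i\ge2$. After shrinking $S$, we have*
$$\|\theta(e_{i_1})\cdots\theta(e_{i_k})\bar\sigma\|=O(|\log|t||^C)$$
*locally uniformly along $S_0$, for all $k\ge0$ and all indices.*

When $\delta=0$, the zero divisor of $s$ may still degenerate along $S_0$. The theorem says that this creates no poles.

### 3.2. Three lemmas

For $u\in F_p\mathcal N$, write $[u]$ for its class in $\operatorname{gr}^F_p\mathcal N$. Write $\xi_t$ for the symbol of $\partial_t$.

**Lemma 3.2.** *Let $\mathcal N$ be a mixed Hodge module and $u\in F_p\mathcal N$. If $[u]\xi_t^k=0$ for some $k$, then $u\in F_pV_{-1}+F_{p-1}$ locally along $t=0$.*

*Proof.* Otherwise there is a minimal $\alpha>-1$ such that $[u]$ has a representative $u'\in F_pV_\alpha$. The class of $u'$ in $\operatorname{gr}_p^F\operatorname{gr}^V_\alpha$ is nonzero. By (H2), so is the class of $u'\partial_t^k$ in $\operatorname{gr}^F_{p+k}\operatorname{gr}^V_{\alpha+k}$. But $u'\partial_t^k\in F_{p+k-1}$, a contradiction. ∎

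Let $a:Z\to\mathbf P$ be a morphism, with $Z$ and $\mathbf P$ smooth and $Z$ of pure dimension $N$. Put
$$\mathcal N(Z)=H^0a_*\mathbb Q^H_Z[N].$$
Then $F_{-N-1}\mathcal N(Z)=0$. On a partial compactification $\overline Z$ with snc boundary $\partial$, the lowest Hodge piece of $\omega_{\overline Z}(*\partial)$ is $\omega_{\overline Z}(\partial)$. Hence a logarithmic top form $\omega$ defines a section $u(\omega)$ of $F_{-N}\mathcal N(Z)$. Let
$$I(\omega)\subset\operatorname{Sym}T_{\mathbf P}$$
be the annihilator of $[u(\omega)]$.

If $b:Z'\to Z$ is étale, the pull-back morphism $\mathcal N(Z)\to\mathcal N(Z')$ gives $I(\omega)\subset I(b^*\omega)$. Equality holds if $b$ is also finite and surjective, because the trace splits that morphism.

**Lemma 3.3.** *Let $Z$ be a finite étale cover of a smooth locally closed subset $Y_0\subset\mathbf P$ of pure dimension $N$. Let $\omega$ be a logarithmic top form on $Z$, and let $g\in\mathcal O(\mathbf P)$. Let $Z_g\subset Z\times\mathbb G_m$ be given by $\zeta^m=g$. Then the form $\zeta\omega$ on $Z_g$ satisfies $I(\omega)\subset I(\zeta\omega)$.*

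*Proof.* We may assume that $\mathbf P$ is affine, with étale coordinates $x_i$. Let $\partial_i$ be the coordinate vector fields and $\xi_i$ their symbols. Map $\mathbb G_m$ to $\mathbb A^1$ by $z=\zeta^m$. On $\mathbf P\times\mathbb A^1$ consider
$$\widetilde{\mathcal N}=\mathcal N(Z)\boxtimes\mathcal N(\mathbb G_m),\qquad\tilde u=u(\omega)\boxtimes\zeta\,dz\in F_{-N-1}\widetilde{\mathcal N}.$$
The form $(\zeta\,dz)\partial_z=-d\zeta$ is again logarithmic over $\mathbb A^1$. So $[\tilde u]$ is killed by $\xi_z$, as well as by $I(\omega)$.

Now use the coordinates $x_i$ and $\tau=z-g$. Their vector fields are $\partial_\tau=\partial_z$ and $\partial_i'=\partial_i+(\partial_ig)\partial_z$. Since $F_{-N-2}\widetilde{\mathcal N}=0$, Lemma 3.2 shows that $\tilde u\in V_{-1}$ along $\tau=0$.

Let $c(x,\xi)\in I(\omega)$ be homogeneous of degree $k$. The symbols of $c(x,\partial')$ and $c(x,\partial)$ agree modulo $\xi_z$, and the $\partial_i'$ preserve $V_\bullet$. Therefore
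$$\tilde u\,c(x,\partial')\in F_{-N+k-2}V_{-1}.$$
Let $\Psi=\operatorname{gr}^V_{-1}\widetilde{\mathcal N}$, a mixed Hodge module on $\{\tau=0\}\cong\mathbf P$. Let $\bar u\in F_{-N}\Psi$ be the image of $\tilde u$. We have shown that $c$ kills $[\bar u]$.

Let $j:\mathbf P'\hookrightarrow\mathbf P$ be the complement of $(\overline{Y_0}\setminus Y_0)\cup\{g=0\}$. The map from $Z\times\mathbb G_m$ is finite over $\mathbf P'\times\mathbb G_m$, and $\tau$ is a smooth function on $Z\times\mathbb G_m$ with zero set $Z_g$. Hence $j^*\Psi=j^*\mathcal N(Z_g)$. Since $\omega\wedge\zeta\,dz=\zeta\omega\wedge d\tau$, this identifies $\bar u$ with $\pm u(\zeta\omega)$.

Adjunction gives a morphism of mixed Hodge modules $\Psi\to H^0j_*j^*\Psi=\mathcal N(Z_g)$. It sends $\bar u$ to $\pm u(\zeta\omega)$, because sections of the target are determined on $\mathbf P'$. So $c\in I(\zeta\omega)$. ∎

**Lemma 3.4.** *Let $(Y,D)\to S$ be locally stable and topologically equisingular. Embed $Y$ in $\mathbf P=\mathbb P^b\times S$, with projection $p:\mathbf P\to S$. Let $O\subset\mathbf P$ be Zariski open, and let $Z_0$ be a $\mu_m$-torsor over $Y_0=O\cap Y_{\rm reg}\setminus\operatorname{Supp}D$. Over $O$, the characteristic variety of $\mathcal N(Z_0)$ meets $p^*T^*S$ only in the zero section.*

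*Proof.* Put $N=\dim Y$. Let $\mathcal L$ be the direct image of $\mathbb C_{Z_0}$ on $Y_0$, and let $j_0:Y_0\hookrightarrow Y\cap O$. The perverse sheaf of $\mathcal N(Z_0)$ is ${}^pH^0(Rj_{0*}\mathcal L[N])$. The trivializations need not preserve $Y_{\rm reg}$, so we first describe this sheaf topologically.

Let $Y_1$ be the set of points of $O\cap Y\setminus\operatorname{Supp}D$ at which $Y$ is a topological manifold. It is Euclidean open. It is also constructible, since the local topological type is constant along connected Whitney strata. So it is Zariski open. A double normal crossing point is not a manifold point. By (F1), the set $\Sigma=Y_1\setminus Y_0$ therefore has dimension at most $N-2$.

Let $i:\Sigma\hookrightarrow Y_1$. Since $Y_1$ is a topological $2N$-manifold, $i^!$ of a constant sheaf is locally the dualizing complex of $\Sigma$ shifted by $[-2N]$. This has two consequences.

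First, $i^!(\mathbb Z/m)$ lies in degrees $\ge4$. So the torsor extends topologically over $Y_1$, and $\mathcal L$ extends to a local system $\mathcal L_1$.

Second, $i^!\mathcal L_1[N]$ lies in perverse degrees $\ge N-\dim\Sigma\ge2$. Let $j_1:Y_1\hookrightarrow Y\cap O$. The localization triangle and the left $t$-exactness of $Rj_{1*}$ give
$${}^pH^0(Rj_{0*}\mathcal L[N])={}^pH^0(\mathcal K),\qquad\mathcal K=Rj_{1*}\mathcal L_1[N].$$

Take a trivialization $W\cong W_0\times\mathbb B$ with $W\subset Y\cap O$. The homeomorphisms of $\mathbb B$ act transitively on $\mathbb B$, and their action on $W$ preserves $W\cap Y_1$. So $W\cap Y_1$ is a product with $\mathbb B$. As $\mathbb B$ is contractible, $\mathcal L_1$ is pulled back from the first factor. Hence $\mathcal K|_W$ is pulled back from $W_0$.

It follows that $\phi_{\chi\circ p}\mathcal K=0$ on $W$ for every local holomorphic submersion $\chi$ on $\mathbb B$. Vanishing cycles commute with perverse cohomology, up to the usual shift, so the same holds for ${}^pH^0(\mathcal K)$. Every nonzero covector in $p^*T^*S$ has the form $d(\chi\circ p)$. The lemma follows from (M). ∎

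### 3.3. Proof of Theorem 3.1

By §3.1 we may take $Y^\circ$ affine and lying over $S^\circ$. Shrink $S$ so that all $R^ih_*\mathbb Q$ are variations on $S^\circ$. Embed $Y\subset\mathbf P=\mathbb P^b\times S$, and put
$$N=n+d,\qquad\varpi=t^{-\delta}dt\wedge dy_2\wedge\dots\wedge dy_d,\qquad\omega=\varpi\wedge\eta .$$
The form $\omega^m$ comes from a section of $m(K_Y+D+\delta f^*S_0)$. By (F1), $\omega$ is logarithmic over $\mathbf P$.

The map $Z\to\mathbf P$ is affine and quasi-finite, so its direct image is exact. The same holds for $j:S^\circ\hookrightarrow S$. Hence
$$\mathcal N:=H^0p_*\mathcal N(Z)=j_*\mathcal V[d].$$
The section $u(\omega)$ induces $u=\pm\varpi\otimes\sigma\in F_{-N}\mathcal N$. It lies in $j_*W_q[d]$, because the quotient has no $t$-torsion. By strictness, its image $\bar u=\pm\varpi\otimes\bar\sigma$ lies in $F_{-N}(j_*\mathcal H[d])$, the lowest Hodge piece.

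*Case $\delta=1$.* By (H3), $\bar u\in V_0$, which means that $\bar\sigma\in\overline{\mathcal H}$. The operators $\nabla_{e_i}$ preserve $\overline{\mathcal H}$, so (H4) gives the estimate.

*Case $\delta=0$.* Cover $\mathbf P$ by affine open sets $O$ such that $\mathcal O(m(K_Y+D))$ has a generator $s_0$ on $Y\cap O$. Write $\varpi^ms=gs_0$ with $g\in\mathcal O(O)$. Let $Z_0\to Y_0$ be the torsor of $m$-th roots of $s_0$, with its logarithmic form $\omega_0$.

Over $Y^\circ\cap O$, the space $(Z_0)_g$ is a finite étale cover of $Z$, and $\omega$ pulls back to $\zeta\omega_0$. Lemma 3.3 and the remarks before it give $I(\omega_0)\subset I(\omega)|_O$. Let
$$\mathcal G=[u(\omega)]\cdot\operatorname{Sym}T_{\mathbf P}\subset\operatorname{gr}^F\mathcal N(Z).$$
Over $O$, its support lies in the characteristic variety of $\mathcal N(Z_0)$. By Lemma 3.4, this support meets $p^*T^*S$ only in the zero section.

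Consider the Koszul complex $C(\mathcal G)=\mathcal G\otimes\bigwedge^{-\bullet}T_{\mathbf P/S}$. Its cohomology sheaves are coherent graded $p^*\operatorname{Sym}T_S$-modules supported on the zero section. They therefore vanish in large degrees. So if $\xi^I$ is a monomial of large degree in the symbols of the $e_i$, the cocycle $[u(\omega)]\xi^I$ has zero class in $R^0p_*C(\mathcal G)$. By (H1),
$$R^0p_*C(\operatorname{gr}^F\mathcal N(Z))=\operatorname{gr}^F\mathcal N .$$
Thus $[u]\xi^I=0$ for large $|I|$. By strictness, $[\bar u]\xi^I=0$ as well.

Consequently, for every $I$, the element $[\bar u]\xi^I$ is killed by a power of $\xi_t$. By Lemma 3.2, it is represented by a section of $V_{-1}=\omega_S\otimes\overline{\mathcal H}$. On $S^\circ$ it equals $\pm\varpi\otimes\theta(e)^I\bar\sigma$. So (H4) gives the estimate. ∎

## 4. A sharp bound for tensors

Let $X$ be a smooth projective variety of dimension $d\geq 1$. Put $K=\mathbb C(X)$ and $T=\operatorname{Der}_{\mathbb C}K$. Let $\Theta=\sum c_PP$ be an snc $\mathbb Q$-divisor with $0\le c_P\le1$.

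At the generic point of a prime divisor $P=\{x_1=0\}$, consider the frame
$$x_1^{c_P}\partial_{x_1},\ \partial_{x_2},\dots,\partial_{x_d},$$
defined after adjoining a root of $x_1$. For a nonzero rational tensor $w$, let $\operatorname{ord}^\Theta_Pw\in\mathbb Q$ be the least order of its coefficients in this frame. It is independent of the coordinates. Put
$$\operatorname{div}_\Theta w=\sum_P(\operatorname{ord}_P^\Theta w)\,P .$$
Linear maps between tensor spaces induced by maps of $\mathrm{GL}_d$-representations do not decrease these orders. For a rational top form, $\operatorname{div}_\Theta$ represents $K_X+\Theta$.

Campana–Păun [CP, Theorem 1.3] prove the following. If $K_X+\Theta$ is pseudo-effective and $\pi$ is an adapted cover, then every quotient of a tensor power of the orbifold cotangent bundle $\pi^*\Omega^1(X,\Theta)$ has nonnegative degree on $\pi^*\alpha$, for every movable class $\alpha$ on $X$.

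A nonzero $\tau\in T^{\otimes k}$ defines such a quotient, of rank one and with first Chern class $-\pi^*\operatorname{div}_\Theta\tau$. By the duality of [BDPP], we obtain:

**(CP)** *If $K_X+\Theta$ is pseudo-effective, then so is $-\operatorname{div}_\Theta\tau$, for all $k\ge0$ and all nonzero $\tau\in T^{\otimes k}$.*

**Lemma 4.1.** *Let $G$ be a graded quotient algebra of $\operatorname{Sym}_KT$, of dimension $\rho\ge1$, with $G_k=0$ for $k>n$. Let $w$ be a generator of the line*
$$\textstyle\bigwedge^\rho G^\vee\subset\mathbf W:=\bigwedge^\rho(\operatorname{Sym}^{\le n}T)^\vee .$$
*Let $H$ be ample and let $\varepsilon\ge0$ be rational. If $K_X+\Theta+\varepsilon H$ is pseudo-effective, then so is*
$$\frac{\rho n}2(K_X+\Theta+\varepsilon H)-\operatorname{div}_\Theta w .$$

*Proof.* Add to $\Theta$ a general member of $|kH|$ with coefficient $\varepsilon/k$, for $k\gg0$. This can only increase $\operatorname{div}_\Theta w$, since $w$ is covariant. So we may assume $\varepsilon=0$.

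Choose any basis $\xi_1,\dots,\xi_d$ of $T$. The value of $w$ on $\xi^{I_1}\wedge\dots\wedge\xi^{I_\rho}$ is nonzero exactly when these monomials form a basis of $G$. In such a basis, at most $\dim\xi_i^jG$ monomials are divisible by $\xi_i^j$. So the total exponent of $\xi_i$ is at most
$$\sum_{j\ge1}\dim\xi_i^jG=\sum_{\text{blocks}}\frac{l(l-1)}2\le\frac{\rho n}2 .$$
Here $l$ runs over the sizes of the Jordan blocks of $\xi_i$ on $G$. These satisfy $l\le n+1$ and sum to $\rho$.

The bound holds in every basis. Hence all weights of the $\mathrm{GL}(T^\vee)$-subrepresentation generated by $w$ have coordinates at most $\rho n/2$.

Decompose the polynomial representation $\mathbf W$ into Schur functors. Choose a summand $\mathbb S_\beta(T^\vee)$ in which $w$ has nonzero projection. By irreducibility, the subrepresentation generated by $w$ surjects onto it. So the number $c=\beta_1$ of columns of $\beta$ is at most $\rho n/2$. If the columns have lengths $p_1,\dots,p_c$, there are equivariant injections
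$$\mathbb S_\beta(T^\vee)\hookrightarrow\bigotimes_{i=1}^c\textstyle\bigwedge^{p_i}T^\vee\hookrightarrow(\det T^\vee)^{\otimes c}\otimes T^{\otimes k},\qquad k=\sum_i(d-p_i).$$
Write the image of $w$ as $\omega^{\otimes c}\otimes\tau$, with $\omega$ a rational top form. Then
$$\operatorname{div}_\Theta w\le c\operatorname{div}_\Theta\omega+\operatorname{div}_\Theta\tau .$$
By (CP), $c(K_X+\Theta)-\operatorname{div}_\Theta w$ is pseudo-effective. Add $(\rho n/2-c)(K_X+\Theta)$. ∎

## 5. The global inequality

Let $\mathcal M$ be an integral closed substack of a moduli stack of $n$-dimensional stable pairs, with coarse space $M$. Fix a sufficiently divisible $m$ and put $r=r_m$. Let $X$ be a smooth projective variety of positive dimension, with a morphism $\mu:X\to M$. Let
$$\Theta=\sum_P(1-1/m_P)P,\qquad m_P\in\{1,2,\dots,\infty\},$$
be an snc divisor.

A *chart* at a prime divisor $P$ consists of a germ $S$ of dimension $\dim X$, a dominant morphism $\nu:S\to X$ taking $S_0$ dominantly to $P$, and a lift $S\to\mathcal M$ of $\mu\nu$. Its *index* is the multiplicity of $S_0$ in $\nu^*P$. Charts exist at every $P$, by the valuative criterion for the proper map $\mathcal M\to M$.

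**Proposition 5.1.** *Suppose every $P$ with $m_P<\infty$ has a chart of index $m_P$ whose family has an equisingular model of level $m$. If $\mu^*\lambda_m$ is big or $K_X+\Theta$ is pseudo-effective, then*
$$\frac n2(K_X+\Theta)-\frac{\mu^*\lambda_m}{mr}$$
*is pseudo-effective.*

*Proof.*

**Step 1: a pluriform.** Choose $k\geq1$ such that $(\det\mathcal E_m)^{\otimes k}$ descends to a line bundle $L$ on $M$. Choose a nonzero rational section $l$ of $\mu^*L$, and put
$$A=\frac{\operatorname{div}l}{mk}=\sum_Pa_PP\ \sim_{\mathbb Q}\ \frac{\mu^*\lambda_m}m .$$
For a sufficiently small dense open $X^\circ\subset X\setminus\operatorname{Supp}A$, the stack $\mathcal X^\circ=(X^\circ\times_M\mathcal M)_{\rm red}$ is an étale gerbe over $X^\circ$. We shrink $X^\circ$ freely below.

Take the $r$-th fibre power of the universal family. It has relative dimension $n'=nr$. A local basis $s_1,\dots,s_r$ of $\mathcal E_m$ gives the section
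$$\sum_{\pi\in\mathfrak S_r}\operatorname{sgn}(\pi)\,s_{\pi(1)}\boxtimes\dots\boxtimes s_{\pi(r)}\tag{2}$$
of its $m$-th relative log canonical bundle. This section is nonzero on every fibre. Formula (2) defines a map from the pull-back of $\det\mathcal E_m$ to that bundle. Its $k$-th power sends $l$ to a nonzero relative log pluriform $s$ of degree $mk$ over $\mathcal X^\circ$.

Let $(E,\theta,\bar\sigma)$ be the Hodge data of $s$. The construction of §3.1 is étale local, so it applies over $\mathcal X^\circ$. A polarization is obtained by taking the trace from a finite étale cover by a variety.

**Step 2: a tensor and a psh function.** Consider
$$\Phi:\operatorname{Sym}T_{\mathcal X^\circ}\to E,\qquad e_1\cdots e_j\mapsto\theta(e_1)\cdots\theta(e_j)\bar\sigma .$$
Its kernel is a graded ideal containing all degrees above $n'$. It descends to $X^\circ$, because the inertia acts trivially on $T_{\mathcal X^\circ}$. At the generic point we get an algebra $G$ as in Lemma 4.1, with $n'$ in place of $n$. Let $\rho$ and $w$ be as in that lemma. Then
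$$\textstyle\bigwedge^\rho\Phi=w(\cdot)\,\gamma\tag{3}$$
for a rational section $\gamma$ of $\bigwedge^\rho E$. After shrinking, $\gamma$ is regular and nowhere zero.

The section $\gamma$ lies in a single Hodge bundle. It is killed by the Higgs field, since $\theta$ acts nilpotently on the image of $\Phi$. By (H4), $\varphi=\log\|\gamma\|$ is a psh function on $X^\circ$.

**Step 3: $\operatorname{div}_\Theta w-\rho A$ is pseudo-effective.** Let $P=\{x_1=0\}$ be a prime divisor, and put $b_P=\operatorname{ord}^\Theta_Pw$. If $m_P<\infty$, take the given chart and put $\delta=0$. Otherwise take any chart and put $\delta=1$. Let $\iota$ be its index.

After shrinking, $\nu^*x_1$ is $t^\iota$ times a unit, $S_0\to P$ is étale, and $S^\circ$ maps to $\mathcal X^\circ$. The frame $e_1,\dots,e_d$ of Theorem 3.1 then spans the same lattice as the frame defining $\operatorname{ord}_P^\Theta$.

On this chart $s=t^{mk\iota a_P}s'$, where $s'$ is a regular section on the fibre power over all of $S$. If $\delta=0$, formula (2) shows that $s'$ pulls back to a regular section on the fibre power of the equisingular model. That fibre power is locally stable and topologically equisingular. By the birational invariance in §3.1, the estimate of Theorem 3.1 holds for $s'$ in both cases.

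After adjoining $t^{1/mk}$, the root covers of $s$ and $s'$ are isomorphic, and their tautological forms differ by the factor $t^{\iota a_P}$. Therefore
$$\|\theta(e)^I\bar\sigma\|=O(|t|^{\iota a_P}|\log|t||^C)\quad\text{for all }I.$$
Evaluate (3) on a wedge of monomials in the $e_i$ on which $w$ has order exactly $\iota b_P$ in $t$. Since $\nu$ is open, we obtain
$$\psi:=\varphi+(b_P-\rho a_P)\log|x_1|\ \le\ C'\log|\log|x_1||$$
near each point of a Zariski dense open subset of $P$.

For $\epsilon>0$, the function $\psi+\epsilon\log|x_1|$ tends to $-\infty$ along $P$, so it extends as a psh function. The maximum principle on discs transverse to $P$ bounds it above, uniformly in $\epsilon$. Hence $\psi$ is locally bounded above, and it extends as a psh function.

Thus $\varphi$ defines a singular metric with psh weights on the $\mathbb Q$-line bundle $\mathcal O(\operatorname{div}_\Theta w-\rho A)$, outside an algebraic subset of codimension at least two. Psh functions extend across such subsets. This proves the claim.

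**Step 4: the threshold.** Fix an ample $H$. Let $\varepsilon_0\ge0$ be the least real number for which $K_X+\Theta+\varepsilon_0H$ is pseudo-effective. For rational $\varepsilon>\varepsilon_0$, add the classes given by Step 3 and Lemma 4.1, and divide by $\rho$. Letting $\varepsilon\to\varepsilon_0$, we find that
$$\frac{nr}2(K_X+\Theta+\varepsilon_0H)-A$$
is pseudo-effective.

If $K_X+\Theta$ is pseudo-effective, then $\varepsilon_0=0$. If $A$ is big, then $K_X+\Theta+\varepsilon_0H$ is big, and minimality again forces $\varepsilon_0=0$. Dividing by $r$ finishes the proof. ∎

## 6. Proof of Theorem A

We may assume $\dim\mathcal X>0$. Let $\mathcal M$ be the reduced closure of the image of the moduli map. Finitely many étale charts with equisingular models cover $\mathcal X\setminus\Delta$. Fix $m$ sufficiently divisible for all of them and for (F2).

Let $X_c$ be the coarse space of $\mathcal X$. It is normal and $\mathbb Q$-factorial. For a prime divisor $P\subset X_c$, put $m_P=\infty$ if $P$ lies in the image of $\Delta$. Otherwise let $m_P$ be the ramification index of $\mathcal X\to X_c$ along $P$. With $\Theta_c=\sum(1-1/m_P)P$, the divisor $K_{\mathcal X}+\Delta$ is the pull-back of $K_{X_c}+\Theta_c$.

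Choose a log resolution $X\to X_c$ on which the moduli map becomes a morphism $\mu:X\to M$. Let $\Theta$ be the strict transform of $\Theta_c$ plus the reduced exceptional divisor. Every prime divisor of $X$ with finite multiplicity comes from a divisor of $\mathcal X\setminus\Delta$. So the chosen étale charts supply the charts required by Proposition 5.1.

If $\Delta$ has normal crossings, then $(X_c,\Theta_c)$ is log canonical, being locally a finite quotient of a log canonical pair. In that case
$$K_X+\Theta=\text{(pull-back of }K_{X_c}+\Theta_c)+\text{(effective exceptional divisor)}.\tag{4}$$

### Parts (a) and (b)

If the variation is maximal, then $\mu^*\lambda_m$ is big by (F2). Under the other hypothesis of (b), $K_X+\Theta$ is pseudo-effective by (4). In both cases Proposition 5.1 applies.

Birational push-forward to $X_c$ preserves pseudo-effectivity and bigness. This gives the first inequality in (b), and the second follows from (1). For maximal variation, $\frac n2(K_{\mathcal X}+\Delta)$ is a big class plus a pseudo-effective class, which proves (a).

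### Sharpness

Let $C$ be a compactified modular curve of full level at least $3$, and let $\Delta$ be its divisor of cusps. Let $Y\to C$ be the Weierstrass model of the universal elliptic curve, with zero section $O$. By the Kodaira–Spencer isomorphism, the Hodge bundle has degree $h=\frac12\deg(K_C+\Delta)>0$.

For rational $0<\epsilon<1$, the family $(Y,\epsilon O)\to C$ is stable, of volume $\epsilon$, and relatively snc outside $\Delta$. We have $K_{Y/C}^2=0$ and $K_{Y/C}\cdot O=h=-O^2$. Hence
$$(K_{Y/C}+\epsilon O)^2=(2\epsilon-\epsilon^2)h .$$
For the $n$-th fibre power, the multinomial formula gives $v=n!\,\epsilon^n$ and
$$\frac{\deg\lambda_{\rm CM}}{(n+1)v}=n\,\frac{(2\epsilon-\epsilon^2)h}{2\epsilon}=\Big(1-\frac\epsilon2\Big)\frac n2\deg(K_C+\Delta).$$
Let $\epsilon\to0$. Together with (1), this shows that $n/2$ cannot be lowered in either inequality.

### Part (c)

Assume $\operatorname{Var}f>0$. Let $X\to B_0\to M$ be the Stein factorization of $\mu$, so that $\dim B_0=\operatorname{Var}f$.

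Flattening and resolution give a *neat model* of $X\to B_0$. It consists of birational morphisms $u:\widehat X\to X$ and $B\to B_0$ from smooth projective varieties, and an induced fibration $g:\widehat X\to B$. Let $\widehat\Theta$ be the strict transform of $\Theta$ plus the reduced $u$-exceptional divisor. We require two properties.

- Every divisor whose image under $g$ has codimension at least two is $u$-exceptional.
- There is an snc divisor $B'\subset B$ such that $\widehat\Theta+g^*B'$ has snc support and $(\widehat X,\widehat\Theta)$ is relatively snc over $B\setminus B'$.

The *orbifold base* is $\Theta_B=\sum_Q(1-1/m_Q)Q$, where
$$m_Q=\min_{g(P)=Q}\ m_P\cdot\operatorname{mult}_P(g^*Q)$$
and $m_P$ is the multiplicity of $P$ in $\widehat\Theta$. It is supported on $B'$. Campana's additivity theorem [Cam, Théorème 7.3] states that if $K_B+\Theta_B$ is big, then for a very general fibre $F$ of $g$,
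$$\kappa(K_X+\Theta)=\kappa(K_F+\widehat\Theta|_F)+\dim B.\tag{5}$$

We check the hypothesis of Proposition 5.1 for $(B,\Theta_B)$. Suppose $m_Q<\infty$, and let $P$ attain the minimum. Then $m_P<\infty$, so $P$ comes from a divisor $\widetilde P$ on one of the chosen étale charts $\widetilde S$ of $\mathcal X\setminus\Delta$. Near a general point of $\widetilde P$, the map $\widetilde S\dashrightarrow B$ is a morphism, $\widetilde P\to Q$ is smooth, and $Q$ pulls back to $m_Q\widetilde P$.

Through this point choose a smooth subvariety $S$ of dimension $\dim B$, transverse to $\widetilde P$, such that $S\cap\widetilde P\to Q$ is étale. After shrinking, $S$ is a chart of index $m_Q$. Since the point is general, $S^\circ$ lies in the open set over which the model is fibrewise birational to the family. Topological equisingularity and local stability are preserved by restriction. So the model restricts to an equisingular model of level $m$ over $S$.

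The map $B\to M$ is generically finite and surjective, so $\lambda_m$ pulls back to a big class. By Proposition 5.1, $K_B+\Theta_B$ is big.

If $\kappa(K_{\mathcal X}+\Delta)\ge0$, then the fibre term in (5) is nonnegative. So (4) and (5) give $\kappa(K_{\mathcal X}+\Delta)\ge\dim B=\operatorname{Var}f$.

Finally, a special pair admits no neat fibration whose orbifold base is positive-dimensional and of general type [Cam]. We have constructed one, so $(\mathcal X,\Delta)$ is not special when $\operatorname{Var}f>0$. ∎
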